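# Optimal Rates of Distributed Stochastic Approximation in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A network of $N$ agents seeks a root of the gradient of a nonconvex sum of local functions on $\mathbb R^l$, with no prior b␣ound on the location of the root. We determine, up to constant factors, the optimal convergence rate for this problem in every fixed dimension $l\ge22$. If the $p$th derivative of the sum is Lipschitz, the minimax residual after $k$ steps is of order $(Nk)^{-p/(3p+1)}$ with noisy gradients, and of order $(Nk)^{-p/(3p+3)}$ with noisy function values. In particular, the exponent $1/4$ of the Robbins–Monro algorithm and the exponent $1/6$ of the Kiefer–Wolfowitz algorithm cannot be improved by any method. The first assertion already holds for $l\ge15$, and without noise gradient descent is optimal for $l\ge8$. Earlier matching lower bounds needed a dimension growing polynomially in the inverse accuracy. The proof hides a single descending valley in a hierarchy of nested plateaus.

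## I. Introduction

Stochastic approximation (SA) began with two recursions. The Robbins–Monro (RM) algorithm [1] finds a root from noisy observations of a vector field, and the Kiefer–Wolfowitz (KW) algorithm [2] finds a stationary point from noisy function values. Their rates near a nondegenerate root are classical [3], and so are the optimal rates of gradient-free methods under strong convexity [4].

Distributed versions of SA were analyzed in [5], [6]. Lei and Chen [6] used expanding truncations to remove both growth conditions on the local functions and prior bounds on the root. Assuming essentially continuity and a Lyapunov function, they proved almost sure convergence, and they applied the result to gradient-free optimization. They left the convergence rate open.

This paper asks what rate is possible under global assumptions of this kind, with no nondegeneracy. We consider gradient fields, for which the objective is itself a Lyapunov function. If the gradient is Lipschitz, a residual $\epsilon$ is reached with $O(\epsilon^{-2})$ exact gradients, $O(\epsilon^{-4})$ noisy gradients, or $O(\epsilon^{-6})$ noisy values. For the second bound see [7], and for its reduction by the factor $N$ in a network see [8].

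The first two bounds were proved optimal by Carmon, Duchi, Hinder and Sidford [9] and by Arjevani et al. [10], and these arguments were extended to networks in [11]. Their hard functions spend a new coordinate on each step of the algorithm, so the dimension grows polynomially in $1/\epsilon$. They therefore leave open the usual regime of SA, in which the dimension is fixed and $\epsilon\to0$.

In that regime, faster methods are known in several cases. On a cube of any fixed dimension, gradient descent is beaten by the methods of Vavasis [12] and of Bubeck and Mikulincer [13]. Without constraints it is beaten for $l=1$ [14] and for $l=2$, where Hollender and Zampetakis [15] obtained the complexity $\Theta(1/\epsilon)$. To our knowledge, it was unknown whether such an improvement exists in every fixed dimension, with or without noise.

The contributions are the following.

1. We show that the classical exponents are optimal as soon as the dimension exceeds an absolute constant. The lower bounds cover all randomized algorithms, every order of smoothness, and additive Gaussian noise. They include noisy function values, for which we know of no earlier tight nonconvex bound.
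2. We give a matching distributed algorithm for switching directed networks, with no growth condition on the local functions. Together these results determine the dependence on the accuracy, the noise level, the smoothness constant, the initial gap and $N$.

The lower bound is the main result. Hiding a descending path is an old idea [16], [17], and it underlies the low-dimensional bounds in [12], [13]. Forcing a long sequence of discoveries, each made expensive by noise, is the principle of [9], [10]. The new ingredient is a recursive construction that fits the whole sequence into a fixed number of coordinates, losing only a constant factor. The upper bound adapts the regularized Taylor models of [18].

Section II formulates the problem. Section III gives the algorithm and the main results, which are proved in Section IV, with one lemma deferred to the Appendix. Section V treats two applications, and Section VI concludes.

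*Notation.* The norm $\|\cdot\|$ is Euclidean, and $\mathbb B(z,R)$ is a closed ball. We write $D^j$ for the $j$th derivative, measured in operator norm. The letter $C$ denotes positive constants depending only on $l$ and $p$.

## II. Problem Formulation and Motivations

### A. Problem Statement

Agent $i\in\{1,\dots,N\}$ has a continuously differentiable function $c_i:\mathbb R^l\to\mathbb R$. Put
$$c=\frac1N\sum_{i=1}^Nc_i,\qquad f=-\nabla c .$$
A point $x$ is an *$\epsilon$-root* if $\|f(x)\|\le\epsilon$.

At step $k$, agent $i$ chooses a point $x_{i,k}$ and receives an observation of one of three types.

- **O0 (exact):** the value and all existing derivatives of $c_i$ at $x_{i,k}$.
- **O1 (noisy gradient):** $-\nabla c_i(x_{i,k})+\sigma\xi_{i,k+1}$.
- **O2 (noisy value):** $c_i(x_{i,k})+\sigma\xi_{i,k+1}$.

The agents then communicate along a digraph $\mathcal G(k)$.

For the lower bound, an *algorithm* is any measurable rule that chooses the query points and the output from all earlier observations of all agents and from independent randomness. Memory, computation and communication are unrestricted. This includes the algorithm of [6] with any step sizes and truncation bounds.

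### B. Motivation Examples

*1) Distributed root seeking.* Under O1, the basic recursion is
$$x_{i,k+1}=\sum_j\omega_{ij}(k)x_{j,k}+\gamma_kO_{i,k+1},\tag{1}$$
where $O_{i,k+1}$ is the observation and the weight matrices are doubly stochastic. The algorithm of [6] reduces to (1) once its truncations cease. In fixed dimension one may also search grids or fit global models, and the question is whether this improves the exponent of (1).

*2) Distributed gradient-free optimization.* Under O2, the observation in (1) is replaced by a difference quotient. The question is whether differencing wastes information contained in the values.

## III. The Algorithm and the Main Results

### A. A Distributed Model-Based Algorithm

Fix an integer $p\ge1$. Choose points $\zeta_1,\dots,\zeta_q$ in the unit ball such that a polynomial of degree at most $p$ is determined by its values there. Its gradients at these points then determine it up to a constant. For each type of data, fix a linear fitting rule that recovers such polynomials, up to a constant.

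The parameters are a radius $h$, a batch size $\mu$ and a number of stages $M$. All agents start from $X_0=0$. Stage $j$ has three parts.

(i) **Observation.** Each agent observes $\mu$ times at each point $X_j+h\zeta_1,\dots,X_j+h\zeta_q$ and forms the sample means.

(ii) **Communication.** The agents flood their sample means through the network, one agent at a time. Each agent averages the $N$ lists and fits the same polynomial model $P_j(s)$ of $c(X_j+s)$.

(iii) **Update.** With a common rule for ties, each agent sets
$$X_{j+1}=X_j+s_j,\qquad s_j\in\arg\min_{\|s\|\le h}\Big\{P_j(s)+\frac{\epsilon}{4h}\|s\|^2\Big\}.\tag{2}$$

The output is chosen uniformly from $X_1,\dots,X_M$. One agent draws the index and includes it in its message.

### B. Assumptions

**A1.** $D^pc$ is $L$-Lipschitz, and $c(0)-\inf c\le\Delta$.

**A2.** Under O1 and O2, the $\xi_{i,k}$ are independent standard Gaussian vectors or scalars, respectively.

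**A3.** The union of any $B$ consecutive graphs $\mathcal G(k)$ is strongly connected. The agents know their labels, $N$ and $B$.

Only the sum is restricted by A1. Under A3 a flood takes at most $(N-1)B$ steps, so part (ii) takes at most $N^2B$ steps.

### C. Main Results

Define
$$\delta=\epsilon^{1+1/p}L^{-1/p},\qquad
V=\begin{cases}0&\text{under O0},\\ \sigma^2/\epsilon^2&\text{under O1},\\ \sigma^2/\delta^2&\text{under O2}.\end{cases}$$
The dimension condition is
$$l\ge\begin{cases}8&\text{under O0},\\ 15&\text{under O1 with }p=1,\\ 22&\text{otherwise}.\end{cases}\tag{3}$$

**Theorem 3.1.** Assume A2 and (3). There is $C=C(l,p)$ with the following property. Suppose that $\Delta\ge C\delta$ and
$$k\le\frac1C\cdot\frac\Delta\delta\cdot\frac{1+V}{N}.$$
Then for every algorithm and every network there is a radially unbounded $C^\infty$ function $c$ satisfying A1 such that, when $c_1=\dots=c_N=c$, the output after $k$ steps is an $\epsilon$-root with probability at most $1/4$.

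**Theorem 3.2.** Assume A1–A3 and $\Delta\ge\delta$, in any dimension. For suitable $h,\mu,M$, the algorithm of Section III-A outputs an $\epsilon$-root with probability at least $3/4$ after at most
$$C\,\frac\Delta\delta\Big(N^2B+\frac VN\Big)$$
steps.

When $\sigma>0$, the two bounds agree up to a constant under O1 and O2 for all sufficiently small $\epsilon$. When $N=B=1$, they agree for every noise level and also under O0.

**Remark 3.3.** Taking $p=1$ and O0 gives the lower bound $L\Delta/(C\epsilon^2)$ for one agent in $\mathbb R^8$. Thus gradient descent is optimal there, even among randomized methods that observe derivatives of all orders.

## IV. Proof of Main Results

We first work in units in which $\epsilon$ and $L$ are constants and $\Delta$ is of order $T$. Put $d=l-1$ and $\beta=p+1$, and write $x=(t,y)\in\mathbb R\times\mathbb R^d$.

The hard function decreases at unit rate in $t$ along a random curve $y=\pi(t)$. Far from the curve it increases in $t$. Smoothness forces a valley of depth $b$ to have width at least of order $b^{1/\beta}$, and a wide valley can be followed with long strides.

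To prevent this, we repeatedly widen the floor of the valley into a *room*. Inside the room, the curve is marked only by a new, shallow valley. At the end of the room, the old valley closes again around a hidden exit. The shallow valley is treated in the same way, recursively.

### A. Auxiliary Construction

Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,1]$, $\theta=1$ on $[2,\infty)$, and $\theta'>0$ on $(1,2)$. A quantity *passes from $A$ to $A'$* on $[s,s']$ if it equals
$$A+(A'-A)\,\theta\Big(1+\frac{t-s}{s'-s}\Big).$$

**Scales.** Let $K$ be a large constant and let $T\ge K$. Define $T_J=T$ and $T_{i-1}=T_i^{13/16}$, with $J$ chosen so that $K\le T_0<K^{16/13}$. Put $R_i=T_i^{4/5}$ and $R_{-1}=T_0^{13/20}$. Then
$$\frac{\sqrt{T_i}}{R_{i-1}}=\frac{R_{i-1}}{R_i}=T_i^{-3/20}\le\frac1{12},\qquad 0\le i\le J.\tag{4}$$

**Rooms.** A room $v$ of level $i$ has an interval $I_v=[s_v,s_v+T_i]$. This interval is divided into the following phases, in order.

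- An *opening* of length $R_i$.
- A sequence of $n_i$ pairs, each consisting of a *move* of length $R_i$ and the interval of a *child* room of level $i-1$.
- A final move, which takes the remaining length before the closing.
- A *closing* of length $R_i$.

Here $n_0=0$, and $n_i=\lfloor(T_i-3R_i)/(T_{i-1}+R_i)\rfloor$ for $i\ge1$. The final move therefore has length at least $R_i$. The *top room* $o$ has level $J$ and interval $[0,T]$. Rooms of level $0$ are *leaves*.

All these intervals are deterministic, and those of a given level are disjoint. For $i\ge1$ we have $n_iT_{i-1}\ge T_i(1-5T_i^{-1/80})$. Since $T_i\ge K^{(16/13)^i}$, for large $K$ the number $m_i$ of rooms of level $i$ satisfies
$$m_i=\prod_{j>i}n_j\ge\frac{T}{2T_i}.\tag{5}$$

**The curve.** Each room $v$ has a center $z_v$ and an exit $e_v$ in $\mathbb R^d$, with $z_o=0$. The *waypoints* of a room $v$ of level $i$ are the centers of its children and its own exit. Each waypoint is $z_v$ plus an offset uniform on $\mathbb B(0,R_i/2)$. All offsets are independent.

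The curve $\pi$ rests at $z_v$ during the opening of $v$, and at $e_v$ during the closing. During each move it passes from its current position to the next waypoint of $v$. On the interval of a child it is defined recursively. By (4) and induction,
$$\pi(I_v)\subset\mathbb B(z_v,3R_i/4).\tag{6}$$

**The valley.** For $1\le a\le b$ and $r\in\mathbb R$, let
$$G(a,b,r)=\int_a^b\theta(rs^{-1/\beta})\,ds.$$
Write $r=\|y-\pi(t)\|$ and $b_v=1+t-s_v$. We define a function $H_v$ on $I_v\times\mathbb R^d$ by induction on the level $i$ of $v$. Outside the intervals of the children, set
$$H_v=\theta(r)+2G(1,b_v,r).\tag{7}$$
On the interval of a child $w$, set
$$H_v=H_w+2\chi\,G(b_w,b_v,\tilde r)+2(1-\chi)\,G(b_w,b_v,r),\qquad \tilde r=\|y-z_w\|-\rho.\tag{8}$$
Here $\rho(t)$ passes from $0$ to $R_{i-1}$ during the opening of $w$ and then stays constant. The function $\chi(t)$ equals $1$ until the closing of $w$, during which it passes to $0$.

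**Lemma 4.1.** The function $H_v$ is $C^\infty$. The following hold with constants independent of the level $i$ and of the offsets.

i) We have $0\le H_v\le2b_v-1$. Equality on the right holds for $y$ outside $\mathbb B(\pi(t),3\sqrt{T_i})$ in case (7), and outside $\mathbb B(z_w,2R_{i-1})$ in case (8). Both balls lie in $\mathbb B(z_v,3R_i/4)$.

ii) $\|D^jH_v\|\le CT_i^{1-j/\beta}$ for $1\le j\le\beta$.

iii) $\|\nabla_yH_v\|\ge\theta'(r)$, and
$$\partial_tH_v\ge2\theta(r)-C\|\nabla_yH_v\|\quad\text{everywhere},$$
$$\partial_tH_v\le2\theta(r)+C\|\nabla_yH_v\|\quad\text{where }r\le2.$$

The proof is in the Appendix.

### B. Location of the Approximate Roots

Define $\tau:\mathbb R\to[0,T]$ by $\tau(1)=1$ and $\tau'(t)=\theta(t+1)\theta(T+1-t)$. Thus $\tau(t)=t$ on $[1,T-1]$. With $\Theta(s)=\int_{-\infty}^s\theta$, put
$$W(t,y)=\Theta\big(\sqrt{1+\|y\|^2}+2-t\big)+\Theta(t-T+3),$$
$$F(t,y)=-\tau(t)+H_o(\tau(t),y)+W(t,y).\tag{9}$$
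The term $W$ is deterministic. It provides a funnel at the start and a wall at the end.

**Lemma 4.2.** The function $F$ is $C^\infty$ and radially unbounded, $\|D^\beta F\|\le C$, and $F(0)-\inf F\le T+2$. There is a constant $\kappa=\kappa(l,p)>0$ such that
$$\|\nabla F(t,y)\|\le\kappa\quad\Longrightarrow\quad\|y-e_o\|\le2.\tag{10}$$

*Proof.* We have $F\ge W-T\ge-T$ and $F(0)\le2$, and $W$ is radially unbounded. The derivatives of $W$ of orders $1,\dots,\beta$ are bounded. So Lemma 4.1 ii) bounds $D^\beta F$ for $1\le t\le T-1$.

For other $t$ the curve is at rest, and the derivative of $H_o$ in its first argument is $2\theta(rb_o^{-1/\beta})$. This function and its derivatives up to order $\beta$ are bounded. Composition with $\tau$ therefore preserves the bound on $D^\beta F$.

For $t\le R_J$, both $H_o$ and $W$ are nondecreasing functions of $\|y\|$. For $t>R_J$, the gradient $\nabla_yH_o$ vanishes outside $\mathbb B(0,3R_J/4)$, while $\nabla_yW$ vanishes inside that ball. In both cases
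$$\|\nabla_yF\|=\|\nabla_yH_o\|+\|\nabla_yW\|.\tag{11}$$
Let $\theta_1=\theta(\sqrt{1+\|y\|^2}+2-t)$ and $\theta_2=\theta(t-T+3)$. Evaluating $H_o$ and $r$ at $(\tau(t),y)$, we have
$$\partial_tF=\tau'\,(\partial_tH_o-1)-\theta_1+\theta_2.$$

Suppose $\|\nabla F\|\le\kappa$, with $\kappa$ small. By (11) and Lemma 4.1 iii), $\theta'(r)\le\kappa$. Hence either $\theta(r)\ge3/4$ or $\theta(r)\le1/4$.

In the first case, $r>1$ and $\partial_tH_o-1\ge1/4$. If $\theta_1>0$, then either $t\le R_J$ and $\|y\|=r$, or $\|y\|>3R_J/4$. So $\|y\|\ge1$, and (11) gives $\theta_1\le\sqrt2\kappa$. In particular $t>1$, because $\theta_1=1$ for $t\le1$. Then $\tau'=1$ or $\theta_2=1$, and $\partial_tF\ge1/4-\sqrt2\kappa>\kappa$. This is a contradiction.

In the second case, $r<2$ and $\partial_tH_o-1\le-1/4$. If $t\le T-2$, then $\theta_2=0$, and either $\tau'=1$ or $\theta_1=1$. This gives $\partial_tF\le-1/4$, again a contradiction. Thus $t>T-2$, so $\pi(\tau(t))=e_o$, and (10) follows. ∎

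### C. Information Carried by One Observation

Fix a leaf $u$, with ancestors $v_0=u,v_1,\dots,v_J=o$. The *past* consists of the offsets of the waypoints visited up to and including $z_u$. The remaining offsets form the *future*.

For a query $x=(t,y)$, put $s=\tau(t)$. Call the query *early* if $s$ is not beyond the opening of $u$. Otherwise its *type* is the least $i$ such that $s$ precedes the closing of $v_i$, or $J$ if there is no such $i$. A query of type $i$ has $s\in I_{v_i}$.

Let $O(x)$ be the noiseless part of the observation of $F$. Put $\nu=0$ under O0, $\nu=2p/(p+1)$ under O1, and $\nu=2$ under O2. Condition (3) gives
$$1+\nu-\frac{3d}{20}\le-\frac1{20}.\tag{12}$$

**Lemma 4.3.** There is a reference answer $O^u(x)$, depending only on $x$ and the past, which equals $O(x)$ for early queries. For a fixed query of type $i$,
$$\mathbb P\big(O(x)\ne O^u(x)\mid\text{past}\big)\le CT_i^{-3d/20}.\tag{13}$$
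Under O1 and O2, also $\|O(x)-O^u(x)\|^2\le CT_i^\nu$.

*Proof.* An early answer depends only on the past, so we keep it. Consider a query of type $i$, and write $v=v_i$. Each $v_j$ with $i\le j<J$ has finished opening and has not begun closing. By (8),
$$H_o=H_v+2\sum_{j=i}^{J-1}G\big(b_{v_j},b_{v_{j+1}},\|y-z_{v_j}\|-R_j\big).$$
The sum depends only on the past. We obtain $O^u$ from (9) by replacing $H_v$ as described below and differentiating the resulting formula. At an endpoint of a phase we use one-sided derivatives, which determine those of the smooth function $H_v$.

If $i=0$, replace $H_v$ by $2b_v-1$. Then (13) is trivial, since $T_0$ is bounded.

If $i\ge1$, then $s$ lies in or after the closing of $v_{i-1}$. There are three cases.

*Case 1: $s$ is in the closing of $w=v_{i-1}$.* Replace $r$ by $+\infty$ in (8), including in $H_w$. The result depends only on the past. It agrees with $H_v$ unless $\|y-e_w\|\le3\sqrt{T_i}$. Given the past, $e_w$ is uniform on a ball of radius $R_{i-1}/2$.

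*Case 2: $s$ is in a later child $w$ of $v$.* Replace $H_v$ by $2b_v-1$. The two agree unless $\|y-z_w\|\le2R_{i-1}$. Given the past, $z_w$ is uniform on a ball of radius $R_i/2$.

*Case 3: $s$ is in a later move of $v$, or in the closing of the top room.* Again replace $H_v$ by $2b_v-1$. The two agree unless $\|y-\pi(s)\|\le3\sqrt{T_i}$. Here
$$\pi(s)=(1-\lambda)e_w+\lambda z,$$
where $w$ is the preceding child, $z$ is the waypoint of $v$ that follows it, and $\lambda\in[0,1]$ is deterministic. The offsets $e_w-z_w$ and $z-z_v$ both belong to the future, and one of them has coefficient at least $1/2$. Conditionally on all other offsets, $\pi(s)$ is therefore uniform on a ball of radius at least $R_{i-1}/4$.

In each case, comparing volumes and using (4) gives (13).

Finally, $H_v$ and its replacement are both bounded by $CT_i$. Their gradients are bounded by $CT_i^{1-1/\beta}$, by Lemma 4.1 ii) and the termwise bounds in its proof. This gives the last assertion. ∎

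### D. Number of Observations

Let $S=1$ under O0. Under O1 and O2, let $S>0$ be the variance of each noise coordinate in the observations of $F$.

**Lemma 4.4.** Assume (3). There is $\eta=\eta(l,p)>0$ such that any sequential algorithm making $n\le\eta ST$ queries outputs a point with $\|\nabla F\|\le\kappa$ with probability at most $1/4$. The probability includes the random offsets.

*Proof.* Charge a query $(t,y)$ to every room $v$ with $\tau(t)\in I_v$. Give each room of level $i$ the budget
$$Q_i=2^{i+6}\eta ST_i.$$
Call a leaf *cheap* if neither it nor any of its ancestors is charged more than its budget.

At most $n/Q_i$ rooms of level $i$ exceed their budget. By (5), they form a fraction at most $2^{-i-5}$ of that level. Rooms of the same level contain equally many leaves. Hence, in every run, at least $15/16$ of the leaves are cheap. Averaging over leaves, it suffices to prove for each fixed leaf $u$ that
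$$\mathbb P(\text{success and }u\text{ is cheap})\le1/8.\tag{14}$$

Modify the algorithm so that it stops and fails just before any query that would exceed the budget of one of $v_0,\dots,v_J$. Its success probability is the left side of (14), and it makes at most $Q_i$ queries of type $i$.

Let $\mathbb P$ be the joint law of the offsets, the random seed and the transcript of the modified algorithm. Let $\mathbb P^u$ be the corresponding law when $O$ is replaced by $O^u$. Under $\mathbb P^u$, the seed and the transcript are independent of the future, given the past. Thus Lemma 4.3 applies under $\mathbb P^u$ to each adaptively chosen query.

Under O1 and O2, the chain rule for relative entropy gives
$$\mathrm{KL}(\mathbb P^u\|\mathbb P)=\frac1{2S}\,\mathbb E^u\sum_{\text{queries }x}\|O(x)-O^u(x)\|^2
\le C\eta\sum_{i=0}^J2^iT_i^{1+\nu-3d/20}\le C\eta.$$
The last step uses (12) and $T_i\ge K^{(16/13)^i}$. By Pinsker's inequality, the total variation distance between the two laws is at most $C\sqrt\eta$.

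Under O0, couple the two runs until the first differing answer. By (13), the total variation distance is at most $C\sum_iQ_iT_i^{-3d/20}\le C\eta$.

Choose $\eta$ so that the distance is at most $1/16$ in either case. Under $\mathbb P^u$, the output is independent of $e_o$, which is uniform on $\mathbb B(0,R_J/2)$. By (10), the success probability under $\mathbb P^u$ is at most $(4/R_J)^d\le1/16$. This proves (14). ∎

### E. Proof of Theorem 3.1

Let $C_1$ bound $\|D^\beta F\|$. Put
$$h=\Big(\frac{C_1\epsilon}{\kappa L}\Big)^{1/p},\qquad A=\frac{\epsilon h}{\kappa},\qquad T=\frac\Delta A-2,\qquad c(x)=AF(x/h).$$
The number $A$ is a constant multiple of $\delta$. So $\Delta\ge C\delta$ ensures $T\ge K$ and $T\ge\Delta/(2A)$.

By Lemma 4.2, $\|D^{p+1}c\|\le AC_1h^{-p-1}=L$ and $c(0)-\inf c\le\Delta$. Moreover, $x$ is an $\epsilon$-root exactly when $\|\nabla F(x/h)\|\le\kappa$.

A network running for $k$ steps can be simulated by a sequential algorithm making $Nk$ queries to $F$. The noise variance becomes $S=\kappa^2\sigma^2/\epsilon^2$ under O1 and $S=\sigma^2/A^2$ under O2. In both cases $S$ is a constant multiple of $V$.

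If $V\ge1$, apply Lemma 4.4 with this $S$. If $V<1$, apply it under O0, from which noisy observations can be simulated. In both cases the success probability, averaged over the offsets, is at most $1/4$. Some fixed choice of offsets therefore has the same property. ∎

### F. Proof of Theorem 3.2

Let
$$E_j=\sup_{\|s\|\le h}\|\nabla P_j(s)-\nabla c(X_j+s)\|.$$
The fitting rule is linear and reproduces the Taylor polynomial of degree $p$, up to a constant. Hence
$$\mathbb E E_j\le CLh^p+\frac{C\sigma}{\sqrt{N\mu}}\quad\text{under O1},\qquad
\mathbb E E_j\le CLh^p+\frac{C\sigma}{h\sqrt{N\mu}}\quad\text{under O2}.$$
Under O0 there is no noise term. Take $h$ to be a small constant multiple of $(\epsilon/L)^{1/p}$, and $\mu=\lceil1+CV/N\rceil$, so that $\mathbb EE_j\le\epsilon/50$.

Comparing $s_j$ with $0$ in (2) gives
$$c(X_{j+1})-c(X_j)\le-\frac{\epsilon}{4h}\|s_j\|^2+hE_j.$$
Sum over $M=\lceil50\Delta/(\epsilon h)\rceil$ stages and use A1:
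$$\frac1M\sum_{j<M}\mathbb P(\|s_j\|=h)\le\frac{4\Delta}{M\epsilon h}+\frac4{50}\le0.16.$$
If $\|s_j\|<h$, first-order optimality gives $\|\nabla P_j(s_j)\|\le\epsilon/2$. Then $X_{j+1}$ is an $\epsilon$-root unless $E_j>\epsilon/2$, which has probability at most $0.04$. The output thus fails with probability at most $0.2$. The number of steps is at most $M(q\mu+N^2B)$, which gives the stated bound. ∎

## V. Rates for the Application Problems

Fix $l,p,L,\Delta,N$, a noise level $\sigma>0$, and a network satisfying A3. Let $\epsilon_k^*$ be the infimum of those $\epsilon$ for which some $k$-step distributed algorithm finds an $\epsilon$-root with probability at least $1/2$ on every problem satisfying A1 and A2. Below, $\asymp$ hides constants depending only on $l$ and $p$. Both corollaries follow by solving the bounds of Theorems 3.1 and 3.2 for $\epsilon$.

### A. Distributed Root Seeking

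**Corollary 5.1.** Under O1 and (3), for all sufficiently large $k$,
$$\epsilon_k^*\asymp\Big(\frac{L^{1/p}\Delta\sigma^2}{Nk}\Big)^{p/(3p+1)}.$$

For $p=1$ the rate is $(Nk)^{-1/4}$. Decentralized stochastic gradient recursions of the type (1) attain it with tuned steps, under the smoothness, heterogeneity and mixing conditions of [8]. The hard problems have identical local functions, so these recursions are rate optimal in every fixed dimension $l\ge15$.

### B. Distributed Gradient-Free Optimization

**Corollary 5.2.** Under O2 with $l\ge22$, for all sufficiently large $k$,
$$\epsilon_k^*\asymp L^{1/(p+1)}\Big(\frac{\Delta\sigma^2}{Nk}\Big)^{p/(3p+3)}.$$

For $p=1$ this is the KW rate $(Nk)^{-1/6}$, so no other use of noisy values improves the exponent given by finite differences.

In both corollaries the exponent increases to $1/3$ as $p\to\infty$. No finite order of smoothness restores the exponent $1/2$ that RM attains near a nondegenerate stable root.

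## VI. Concluding Remarks

We have determined the minimax rates of distributed SA for gradient fields in every fixed dimension $l\ge22$, for noisy gradients and for noisy values. They show that the slow worst-case rates of the classical recursions do not depend on the dimension being large.

Several questions remain. We do not claim that the thresholds $8$, $15$ and $22$ are the least possible. For exact observations and $p=1$, the dimensions $3\le l\le7$ are settled neither here nor in [15]. The hard function depends on $\epsilon$, and its roots lie at distance of order $\Delta/\epsilon$ from the starting point, so the results do not determine the complexity on a fixed bounded domain. Finally, the lower-order network term in Theorem 3.2 has not been optimized.

## Appendix: Proof of Lemma 4.1

**Properties of $G$.** The function $G(a,b,r)$ is additive in the interval $[a,b]$ and nondecreasing in $r$. It equals $0$ for $r\le a^{1/\beta}$, and $b-a$ for $r\ge2b^{1/\beta}$. We have
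$$-\partial_s\theta(rs^{-1/\beta})=\frac r{\beta s}\,\partial_r\theta(rs^{-1/\beta}),$$
and $0\le r/(\beta s)\le1$ wherever these derivatives are nonzero. Integrating over $[a,b]$ gives
$$0\le\theta(ra^{-1/\beta})-\theta(rb^{-1/\beta})\le\partial_rG(a,b,r).\tag{A.1}$$

For $r\ge1$, every partial derivative of $G$ of order $0\le j\le\beta$ is bounded by
$$C\min\{r,b^{1/\beta}\}^{\beta-j}.\tag{A.2}$$
For $j=0$ this follows from $G\le\min\{r^\beta,b\}$. For $j\ge1$, the integrand $s^{-j/\beta}\theta^{(j)}(rs^{-1/\beta})$ of $\partial_r^jG$ is supported on $(r/2)^\beta\le s\le r^\beta$. This gives (A.2) for derivatives in $r$ alone. Any derivative involving $a$ or $b$ is bounded by a constant.

**Smoothness and i).** Each term of (7) and (8) is constant near the points where the norm in its argument is not differentiable. During the opening of a child $w$, formula (8) differs from (7) by
$$2\big[G(b_w,b_v,r-\rho)-G(b_w,b_v,r)\big].$$
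During its closing, the difference is
$$2\chi\big[G(b_w,b_v,\tilde r)-G(b_w,b_v,r)\big].$$
These vanish to infinite order at the respective endpoints of $I_w$. Hence $H_v$ is $C^\infty$.

The bounds $0\le H_v\le2b_v-1$ follow by induction. Since $2b_v^{1/\beta}\le3\sqrt{T_i}$, formula (7) equals $2b_v-1$ when $r\ge3\sqrt{T_i}$. In (8), if $\|y-z_w\|\ge2R_{i-1}$, then $H_w=2b_w-1$ and $r,\tilde r\ge R_{i-1}\ge3\sqrt{T_i}$. So again $H_v=2b_v-1$. In case (7) we have $\|\pi(t)-z_v\|\le(R_i+R_{i-1})/2$, and in case (8) we have $\|z_w-z_v\|\le R_i/2$. The stated containments now follow from (4).

**Reduction to one formula.** We prove ii) and iii) by induction on the level. Suppose that $t$ lies between the opening and the closing of a child $w$.

If $\|y-z_w\|<R_{i-1}+1$, then $H_v=H_w$ locally. The inductive hypothesis applies, with no change in the constants.

If $\|y-z_w\|>R_{i-1}$, then $H_w=2b_w-1$. Also $r\ge R_{i-1}/4\ge3\sqrt{T_i}$, by (4) and (6). Consequently, at these points and in all remaining phases,
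$$H_v=\theta(r)+2G(1,b_w,r)+2\chi G(b_w,b_v,\tilde r)+2(1-\chi)G(b_w,b_v,r).\tag{A.3}$$
Formula (7) is included by taking $b_w=b_v$ and $\chi=0$.

Wherever (A.3) is used and is not locally independent of $r$, the curve is either at rest or in a move of $v$. There $\|\pi^{(j)}\|\le CR_i^{1-j}$ for $1\le j\le\beta$. In addition,
$$|\rho^{(j)}|\le CR_{i-1}^{1-j},\qquad|\chi^{(j)}|\le CR_{i-1}^{-j}.$$

**Proof of ii).** Let $g$ be $r$ or $\tilde r$. A term of (A.3) containing $g$ vanishes for $g\le1$. For $g>1$, put $\lambda=\min\{g,T_i^{1/\beta}\}$. Wherever the term depends on $g$, the preceding bounds give $\|D^jg\|\le C\lambda^{1-j}$.

By (A.2) and the chain rule, the $j$th derivative of each composed function $G$ is at most
$$C\lambda^{\beta-j}\le CT_i^{1-j/\beta},\qquad0\le j\le\beta.$$
Multiplication by $\chi$ or $1-\chi$ preserves this bound, because $R_{i-1}\ge T_i^{1/\beta}$. The derivatives of $\theta(r)$ are bounded by constants. This proves ii).

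**Proof of iii).** Each term of (A.3) is nondecreasing in its radial argument. During an opening, all terms have the same center. After the opening, the term containing $\tilde r$ has a nonzero $y$-gradient only where $\|y-z_w\|>R_{i-1}$, and there the other terms are constant in $y$. So the $y$-gradients never cancel:
$$\|\nabla_yH_v\|=\theta'(r)+2\partial_rG(1,b_w,r)+2\chi\,\partial_rG(b_w,b_v,\tilde r)+2(1-\chi)\,\partial_rG(b_w,b_v,r).\tag{A.4}$$
In particular, $\|\nabla_yH_v\|\ge\theta'(r)$.

Now differentiate (A.3) in $t$. The contributions of $\pi'$ and $\rho'$ are at most $C$ times (A.4) in absolute value. By (A.1), the contributions of $b_w'=b_v'=1$ sum to $2\theta(r)$, with an error at most (A.4). The remaining contribution is
$$2\chi'\big[G(b_w,b_v,\tilde r)-G(b_w,b_v,r)\big].\tag{A.5}$$

This term occurs only during the closing of $w$. There $\chi'\le0$, and $\tilde r\le r$ because $\|e_w-z_w\|\le R_{i-1}$. Hence (A.5) is nonnegative. It vanishes for $r\le2$, since $b_w^{1/\beta}\ge2$ during the closing when $K$ is large. Both inequalities in iii) follow. ∎

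## References

[1] H. Robbins and S. Monro, "A stochastic approximation method," *Ann. Math. Statist.*, vol. 22, 1951.

[2] J. Kiefer and J. Wolfowitz, "Stochastic estimation of the maximum of a regression function," *Ann. Math. Statist.*, vol. 23, 1952.

[3] H.-F. Chen, *Stochastic Approximation and Its Applications*. Kluwer, 2002.

[4] B. T. Polyak and A. B. Tsybakov, "Optimal order of accuracy of search algorithms in stochastic optimization," *Probl. Inf. Transm.*, vol. 26, 1990.

[5] P. Bianchi, G. Fort, and W. Hachem, "Performance of a distributed stochastic approximation algorithm," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[6] J. Lei and H.-F. Chen, "Distributed stochastic approximation algorithm with expanding truncations," arXiv:1410.7180.

[7] S. Ghadimi and G. Lan, "Stochastic first- and zeroth-order methods for nonconvex stochastic programming," *SIAM J. Optim.*, vol. 23, 2013.

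[8] A. Koloskova, N. Loizou, S. Boreiri, M. Jaggi, and S. U. Stich, "A unified theory of decentralized SGD with changing topology and local updates," *ICML*, 2020.

[9] Y. Carmon, J. C. Duchi, O. Hinder, and A. Sidford, "Lower bounds for finding stationary points I," *Math. Program.*, vol. 184, 2020.

[10] Y. Arjevani, Y. Carmon, J. C. Duchi, D. J. Foster, N. Srebro, and B. Woodworth, "Lower bounds for non-convex stochastic optimization," *Math. Program.*, vol. 199, 2023.

[11] Y. Lu and C. De Sa, "Optimal complexity in decentralized training," *ICML*, 2021.

[12] S. A. Vavasis, "Black-box complexity of local minimization," *SIAM J. Optim.*, vol. 3, 1993.

[13] S. Bubeck and D. Mikulincer, "How to trap a gradient flow," *COLT*, 2020.

[14] S. Chewi, S. Bubeck, and A. Salim, "On the complexity of finding stationary points of smooth functions in one dimension," *ALT*, 2023.

[15] A. Hollender and M. Zampetakis, "The computational complexity of finding stationary points in non-convex optimization," *COLT*, 2023.

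[16] D. Aldous, "Minimization algorithms and random walk on the $d$-cube," *Ann. Probab.*, vol. 11, 1983.

[17] M. D. Hirsch, C. H. Papadimitriou, and S. A. Vavasis, "Exponential lower bounds for finding Brouwer fixed points," *J. Complexity*, vol. 5, 1989.

[18] E. G. Birgin, J. L. Gardenghi, J. M. Martínez, S. A. Santos, and Ph. L. Toint, "Worst-case evaluation complexity for unconstrained nonlinear optimization using high-order regularized models," *Math. Program.*, vol. 163, 2017.
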